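\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\usepackage[left=2.3cm,right=2.3cm,top=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\renewcommand{\i}{\mathrm{i}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\uH}{\underline{H}}
\newcommand{\law}{\overset{\rm d}{=}}

\title{Critical and supercritical multiplicative chaos for the characteristic polynomial of the C$\beta$E}
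\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lambert and Najnudel showed that subcritical powers of the characteristic polynomial of the circular $\beta$-ensemble converge to Gaussian multiplicative chaos. We find the limit for every $\beta>0$ and every exponent for which the power is integrable, including negative powers and exponentials of the counting function. At the critical exponent the limit is the critical chaos. Beyond it, the limit is a purely atomic stable measure directed by the critical chaos. As a consequence, the low temperature partition function has the limit law predicted by the freezing scenario of Fyodorov, Hiary and Keating, up to a scale factor, and the limiting Gibbs measure has Poisson--Dirichlet weights.
\end{abstract}

\maketitle
\tableofcontents

\section{Intro}

\subsection{Main result}
Fix $\beta>0$ and put $\bT=\mathbb R/2\pi\mathbb Z$. The \emph{circular $\beta$-ensemble} (C$\beta$E) consists of $n$ random angles with density proportional to $\prod_{j<k}|e^{\i\theta_j}-e^{\i\theta_k}|^\beta$. Its characteristic polynomial is $\X_n(z)=\prod_j(1-ze^{-\i\theta_j})$, and $\log\X_n$ is the sum of the principal logarithms of the factors. Up to a constant factor, $\mathcal Y_n(\theta)=\Im\log\X_n(e^{\i\theta})$ is a centred eigenvalue counting function. For $\gamma\in\bC$ we study the positive density
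\[
|\X_n^\gamma(e^{\i\theta})|:=\exp\Re\big(\gamma\log\X_n(e^{\i\theta})\big)=|\X_n(e^{\i\theta})|^{\Re\gamma}\,e^{-\Im\gamma\,\mathcal Y_n(\theta)} .
\]
It is integrable on $\bT$ exactly when $\Re\gamma>-1$. We determine its limit on the whole of this half-plane.

We work in the coupling of Killip and Nenciu \cite{KN}, recalled in Section~\ref{sec:coupling}. In this coupling $\log\X_n$ converges almost surely, in the open unit disk, to a Gaussian analytic function $\varphi$ with $\E\varphi(z)\overline{\varphi(w)}=-\frac2\beta\log(1-z\bar w)$; see \cite{CN,LN}. If $\lambda=|\zeta|/\sqrt{2\beta}<1$, the \emph{Gaussian multiplicative chaos} (GMC) of the field $\Re(\zeta\varphi)$ is
\begin{equation}\label{GMC}
\mu^\zeta(f)=\lim_{r\to1}\int_\bT\frac{|e^{\zeta\varphi(re^{\i\theta})}|}{\E|e^{\zeta\varphi(r)}|}f(\theta)\frac{\dd\theta}{2\pi},\qquad f\in C(\bT),
\end{equation}
where the limit holds in $L^1$ \cite{Ber}. The Fyodorov--Bouchaud formula, proved in \cite{Remy,CN}, states that $\mu^\zeta(\bT)\law\mathbf e^{-\lambda^2}/\Gamma(1-\lambda^2)$, with $\mathbf e$ a standard exponential variable. For $|\sigma|^2=2\beta$, we normalize the \emph{critical chaos} by
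\begin{equation}\label{crit}
\D^\sigma=\lim_{\lambda\uparrow1}\frac{\mu^{\lambda\sigma}}{1-\lambda^2},\qquad\text{so that}\qquad \D^\sigma(\bT)\law 1/\mathbf e .
\end{equation}
This way of constructing critical chaos is studied in \cite{APS,Pow}. The limit holds in probability, and its existence is reproved in Section~\ref{sec:crit} for the values of $\sigma$ that we use. Measures on $\bT$ carry the weak topology throughout.

Our first result goes up to and including the critical circle.

\begin{theorem}\label{thm:crit}
Let $\Re\gamma>-1$. As $n\to\infty$, in probability,
\[
\frac{|\X_n^\gamma(e^{\i\theta})|}{\E|\X_n^\gamma(1)|}\frac{\dd\theta}{2\pi}\to\mu^\gamma\quad\text{if }|\gamma|^2<2\beta,
\qquad\quad
\sqrt{\pi\log n}\,\frac{|\X_n^\gamma(e^{\i\theta})|}{\E|\X_n^\gamma(1)|}\frac{\dd\theta}{2\pi}\to\D^\gamma\quad\text{if }|\gamma|^2=2\beta .
\]
\end{theorem}

For $\gamma$ real or purely imaginary, the first limit is the main theorem of Lambert and Najnudel \cite{LN}. Our main result covers all the remaining exponents.

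\begin{theorem}\label{thm:super}
Let $\Re\gamma>-1$ and suppose that $p:=|\gamma|/\sqrt{2\beta}>1$. Put $\sigma=\gamma/p$ and
\[
M_n(\dd\theta)=\frac{(\log n)^{3p/2}}{n^{2p-1}}\,|\X_n^\gamma(e^{\i\theta})|\,\frac{\dd\theta}{2\pi}.
\]
There is a constant $C_\star=C_\star(\beta,\gamma)\in(0,\infty)$ such that, for every continuous $f\ge0$ and every bounded random variable~$\xi$,
\[
\lim_{n\to\infty}\E\big[\xi e^{-M_n(f)}\big]=\E\big[\xi\exp\big(-C_\star\D^\sigma(f^{1/p})\big)\big].
\]
Thus $M_n$ converges in law, jointly with $\varphi$, to $\sum_jx_j\delta_{\vartheta_j}$, where given $\varphi$ the points $(\vartheta_j,x_j)$ form a Poisson process on $\bT\times(0,\infty)$ with intensity
\[
\frac{C_\star}{p\,\Gamma(1-1/p)}\,\D^\sigma(\dd\vartheta)\,\frac{\dd x}{x^{1+1/p}} .
\]
\end{theorem}

Since $\xi$ is arbitrary and the conditional law of the limit is not degenerate, this convergence cannot hold in probability. The constant $C_\star$ is given by a limit (see \eqref{cdef} and Section~\ref{sec:steps}), and we do not have a closed form for it.

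\begin{cor}[Freezing]\label{cor:freeze}
Under the assumptions of Theorem~\ref{thm:super}, for $x>0$,
\[
\lim_{n\to\infty}\E\exp\big(-x^pM_n(\bT)\big)=2\sqrt{C_\star x}\,K_1\big(2\sqrt{C_\star x}\big),
\]
where $K_1$ is the modified Bessel function. The Gibbs measure $M_n/M_n(\bT)$ converges in law to $\sum_jw_j\delta_{\vartheta_j}$. Here the $\vartheta_j$ are conditionally independent samples from $\D^\sigma/\D^\sigma(\bT)$, and $(w_j)$ is an independent Poisson--Dirichlet sequence with parameters $(\sqrt{2\beta}/|\gamma|,0)$.
\end{cor}

The first claim follows from \eqref{crit} and $\int_0^\infty e^{-u-z/u}\dd u=2\sqrt zK_1(2\sqrt z)$. The second is the description of the Poisson--Dirichlet law by the normalized jumps of a stable subordinator \cite{PY}.

\medskip
The proofs are arranged as follows.
\begin{itemize}[leftmargin=*]\setlength\itemsep{.4em}
\item Section~\ref{sec:reg} bounds the $L^1$ modulus of continuity of the densities. This lets us control the supercritical mass by first moments of the \emph{critical} density. It takes the place of estimates on the maximum, which is infinite for negative powers, and it works precisely when $\Re\gamma>-1$.
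\item Section~\ref{sec:BM} compares the field at several points with independent diffusions. We deduce a law of large numbers for the mass of the points that respect a barrier.
\item Section~\ref{sec:crit} proves Theorem~\ref{thm:crit}.
\item Section~\ref{sec:super} proves Theorem~\ref{thm:super}. We stop the recursion at step $ne^{-\ell}$ and make a Poisson approximation for the remaining steps. It is valid for a wide range of $\ell$, and comparing different values of $\ell$ shows that the intensity has a finite and positive limit.
\end{itemize}
Appendices~\ref{A:model} and~\ref{A:BM} contain the facts about the model and about Brownian motion that we need.

\subsection{C$\beta$E coupling; the derivative martingale}\label{sec:coupling}
Let $(\alpha_j)_{j\ge0}$ be independent and rotation invariant, with $\P[|\alpha_j|^2\ge r]=(1-r)^{\beta_j}$ and $\beta_j=\beta(j+1)/2$. Let $\eta$ be an independent uniform angle. These variables generate our probability space. For $|z|\le1$, set $\varphi_0=0$, $B_0=z$ and
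\begin{equation}\label{rec}
\varphi_{j+1}=\varphi_j+\log(1-\alpha_jB_j),\qquad B_{j+1}=z\,\frac{B_j-\bar\alpha_j}{1-\alpha_jB_j}.
\end{equation}
On the circle, $B_j(e^{\i\theta})=e^{\i\varpi_j(\theta)}$, where $\varpi_j(\theta)=(j+1)\theta-2\Im\varphi_j(e^{\i\theta})$ is the Pr\"ufer phase. By \cite{KN} (see \cite[Section 1]{LN}), the characteristic polynomials are realized by
\begin{equation}\label{charpoly}
\log\X_{n+1}=\varphi_n+\log(1-e^{\i\eta}B_n).
\end{equation}

We use logarithmic time. Given $\zeta$ with $\Re\zeta>-1$ and $t\ge0$, write $k=\lfloor e^t\rfloor$ and
\[
F_t(\theta)=\frac{|e^{\zeta\varphi_k(e^{\i\theta})}|}{\E|e^{\zeta\varphi_k(1)}|}=e^{t-H_t(\theta)},\qquad \psi_t(\theta)=\Im\varphi_k(e^{\i\theta}),\qquad W_t(f)=\int_\bT fF_t\frac{\dd\theta}{2\pi}.
\]
The first formula defines $H_t$. Both $F_t(\theta)$ and $W_t(f)$ are martingales for the filtration $\F_t$ generated by $(\alpha_j)_{j<\lfloor e^t\rfloor}$. If $|\zeta|^2<2\beta$, then
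\begin{equation}\label{mart}
W_t(f)=\E[\mu^\zeta(f)\,|\,\F_t],\qquad\text{hence}\qquad W_t(f)\to\mu^\zeta(f)\quad\text{almost surely}.
\end{equation}
This identity is due to \cite{LN} for real or imaginary $\zeta$. We check in Appendix~\ref{A:model} that their argument extends to all $\zeta$. At criticality, we prove the following.

\begin{proposition}\label{prop:der}
Let $\zeta=\sigma$, with $|\sigma|^2=2\beta$ and $\Re\sigma>-1$. For $f\in C(\bT)$, let $D_t(f)=\int fF_t\,(H_t^+\wedge t)\frac{\dd\theta}{2\pi}$. The limit \eqref{crit} exists in probability, and there is $c>0$ such that
\[
\E\big[1\wedge|D_t(f)-\D^\sigma(f)|\big]+\E\big[1\wedge|\sqrt{\pi t}\,W_t(f)-\D^\sigma(f)|\big]=O(t^{-c}).
\]
\end{proposition}

For the real and imaginary parts of the field, the convergence of the derivative martingale is due to Paquette and Zeitouni \cite{PZ}, and its limit was identified by Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ}. We give a different proof, because we need every direction $\sigma$ and a rate.

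\subsection{Related results and state of the art}\

\paragraph{\bf Subcritical chaos and moments}
For $\beta=2$, convergence to subcritical GMC was proved in \cite{Webb,NSW}, and \cite{LN} treats all $\beta$. Since then, Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} have obtained Fisher--Hartwig asymptotics for all $\beta$, including mixed weights of modulus and argument. Moments of the partition function are studied in \cite{AN,CMNN}. The words critical and supercritical refer there to the order of the moment. Those moments are governed by rare events, whereas our results concern typical values.

\medskip
\paragraph{\bf The maximum}
The centred maximum of $\log|\X_n|$ is tight by \cite{CMN}. It converges in law by \cite{PZ}, which also gives a Poisson approximation for the landscape near the extremes. The limit law was identified in \cite{LNPZ}, which settles the Fyodorov--Hiary--Keating conjecture for the maximum. The papers \cite{PZ,LNPZ} are the closest to ours, although we do not use their results.

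\medskip
\paragraph{\bf Freezing}
The freezing scenario goes back to \cite{DS}. It was developed for the circular log-correlated model in \cite{FB} and for characteristic polynomials in \cite{FHK,FK}, where the Bessel function of Corollary~\ref{cor:freeze} is predicted. For $\beta=2$, the leading order of the free energy was found in \cite{ABB}. For Gaussian fields, the critical limits are due to \cite{DRSV,DRSV2} and the analogue of Theorem~\ref{thm:super} to Madaule, Rhodes and Vargas \cite{MRV}; see also \cite{BH}. To our knowledge, Theorem~\ref{thm:super} and Corollary~\ref{cor:freeze} are new even for $\beta=2$. The absence of a Poisson--Dirichlet description in that case is noted in \cite{Oui}.

\medskip
\paragraph{\bf Origin of the methods}
Lemma~\ref{lem:affine}, and the idea of averaging it over rotations, come from \cite{LN}. The diffusion of Lemma~\ref{lem:couple} is that of Killip and Stoiciu \cite{KS}, and freezing the phase on blocks is used in \cite{CMN,PZ,LN}. Our truncated second moments follow \cite{AS,Ber,Lac}. Conditioning shortly before the final time, and obtaining the constant from a Cauchy criterion, are ideas from the study of extremes \cite{BDZ,PZ}. Lemma~\ref{lem:besov} is a form of the classical Besov embedding.

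\medskip
\paragraph{\bf Open questions}
We leave open the value of $C_\star$, and the convergence of the complex-valued powers $\X_n^\gamma$, taken without the modulus.

\subsection{Notations}
In Sections~\ref{sec:reg}--\ref{sec:crit}, $\zeta$ ranges over a compact subset of $\{\Re\zeta>-1,\ 0<|\zeta|^2\le2\beta\}$. We put
\[
\lambda=|\zeta|/\sqrt{2\beta},\qquad \varepsilon=1-\lambda^2,
\]
and we fix $\kappa$ with $0<\kappa<\min(1,1+\Re\zeta)$ on this set. The constants $c,C,m_0$, and those implied by $\lesssim$, may depend on $\beta$, on the compact set, on fixed exponents such as $\kappa$, and on the test function.

We write $\E_t=\E[\,\cdot\,|\F_t]$. The length of an arc $I$ is $|I|$, and $d$ denotes the distance on $\bT$ between two points $\theta,\theta'$. The notation
\[
X=O_*(\delta)\qquad\text{means}\qquad\E[1\wedge|X|]\lesssim\delta .
\]
It implies $xX=O_*((1+x)\delta)$ for deterministic $x\ge0$. By Jensen's inequality, it holds as soon as $\E_t|X|=O_*(\delta)$.

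The parameter $T$ is large and $L=(\log T)^2$, so that $e^{-cL}$ is smaller than any power of $1/T$. When the polynomial $\X_{n+1}$ is involved, $T=\log n$. By \eqref{charpoly}, its normalized density is
\[
F^*(\theta):=\frac{|\X_{n+1}^\zeta(e^{\i\theta})|}{\E|\X_{n+1}^\zeta(1)|}=F_T(\theta)\,\kk(\eta+\varpi_n(\theta)),
\]
where $\kk(x)$ is the multiple of $|(1-e^{\i x})^\zeta|$ that has mean one. For $q\ge1$ we use the norms
\[
\|G\|_q=n^{1/q-1}\Big(\int_\bT|G|^q\dd\theta\Big)^{1/q}.
\]

\section{Regularity of the densities}\label{sec:reg}

\subsection{Dependence on the phases}
Let $m\le n$. Start the recursion \eqref{rec} from $B_m=b$, and at step $j$ replace $z$ by a deterministic number $z_j$. Here $|b|\le1$ and $|z_j|\le1$. Set
\[
S(b)=\sum_{j=m}^{n-1}\log(1-\alpha_jB_j),\qquad S^*(b)=S(b)+\log(1-e^{\i\eta}B_n).
\]

\begin{lemma}\label{lem:affine}
There is a random $w$ with $|w|\le1$, not depending on $b$, such that $S(b)=S(0)+\log(1-bw)$. Moreover $(S(0),w)\law(S(0),\tau w)$ whenever $|\tau|=1$. The same statement holds for $S^*$.
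\end{lemma}

\begin{proof}
Let $u_j=\prod_{m\le k<j}(1-\alpha_kB_k)$ and $v_j=B_ju_j$. Then $(u_m,v_m)=(1,b)$ and
\[
u_{j+1}=u_j-\alpha_jv_j,\qquad v_{j+1}=z_j(v_j-\bar\alpha_ju_j).
\]
So $e^{S}=u_n$ and $e^{S^*}=u_n-e^{\i\eta}v_n$ are affine in $b$. For $|b|<1$ we have $|B_j|<1$, so that $S$ and $S^*$ are analytic in $b$. This gives the formula, which extends to $|b|=1$ by continuity. If all the $\alpha_j$ and $e^{\i\eta}$ are multiplied by $\tau$, then $(u_j,\tau v_j)$ solves the original recursion started from $(1,\tau b)$. This operation preserves the law, fixes $S(0)$ and multiplies $w$ by $\tau$.
\end{proof}

For $b=e^{\i\omega}$ and $z_j=e^{\i\theta_j}$, define
\[
R_{m,n}(\omega,\theta_\bullet)=|e^{\zeta S}|/\E|e^{\zeta S}|,\qquad R^*_{m,n}(\omega,\theta_\bullet)=|e^{\zeta S^*}|/\E|e^{\zeta S^*}| .
\]
By rotation invariance, the laws of these variables do not depend on $(\omega,\theta_\bullet)$. We write $\theta$ for a constant sequence, so that $F^*(\theta)=R^*_{0,n}(\theta,\theta)$.

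\begin{lemma}\label{lem:mod}
Suppose that $|\theta_j-\theta_j'|\le\delta$ for all $j$ and that $\theta_j=\theta'_j$ for $j\ge k$. Then, uniformly in $m\le n$,
\[
\E|R_{m,n}(\omega,\theta_\bullet)-R_{m,n}(\omega',\theta'_\bullet)|\lesssim(|\omega-\omega'|+k\delta)^\kappa ,
\]
and likewise for $R^*$. In particular,
\begin{equation}\label{mod}
\E|F_t(\theta)-F_t(\theta')|\lesssim(e^td)^\kappa,\qquad \E|F^*(\theta)-F^*(\theta')|\lesssim(nd)^\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\delta=0$. Let $g_r(x)=|(1-re^{\i x})^\zeta|$ and $a=\max(0,-\Re\zeta)$. For $0\le r\le1$ and $|x|\le\pi$, we have $g_r(x)\lesssim|x|^{-a}$ and $|g_r'(x)|\lesssim|x|^{-1-a}$. Since $\kappa<1-a$, it follows that $\int|g_r(x+h)-g_r(x)|\dd x\lesssim|h|^\kappa$. Also $g_r$ has mean at least $1$, by Jensen's inequality. We average over $\tau$ in Lemma~\ref{lem:affine} and obtain
\[
\E\big||e^{\zeta S(e^{\i\omega})}|-|e^{\zeta S(e^{\i\omega'})}|\big|\lesssim|\omega-\omega'|^\kappa\,\E|e^{\zeta S(0)}|\le|\omega-\omega'|^\kappa\,\E|e^{\zeta S(e^{\i\omega})}| .
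\]
The same computation applies to $S^*$. This proves the case $\delta=0$.

We may now assume that $\omega=\omega'$, $k\le n$ and $k\delta\le1$. Cut $[m,k)$ into single steps below $m_0$ and dyadic blocks above $m_0$. Change $\theta_\bullet$ into $\theta_\bullet'$ one block at a time, and consider the change on a block $[l,l')$. Condition on the coefficients before $l$, whose factor has mean one. Let $R,R'$ be the two normalized factors produced by the block, and let $\Theta$ be the difference of the two phases at step $l'$. By the case $\delta=0$, applied from step $l'$ onwards, the change costs at most
\[
\E|R-R'|+C\,\E[R\,|\Theta|^\kappa]
\]
in $L^1$. For a single step, $R=R'$ and $|\Theta|\le\delta$.

For a dyadic block, let $e_j$ be the difference of the two sums of logarithms over $[l,j)$. It is a martingale, and the two phases at step $j$ differ by at most $l\delta+2|e_j|$. Expanding the logarithm in a power series gives
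\[
\E|\log(1-\alpha_je^{\i x})-\log(1-\alpha_je^{\i x'})|^2\le|x-x'|^2\,\E\frac{|\alpha_j|^2}{1-|\alpha_j|^2}=\frac{|x-x'|^2}{\beta_j-1}.
\]
Hence $\E|e_{j+1}|^2\le\E|e_j|^2+Cj^{-1}\big((l\delta)^2+\E|e_j|^2\big)$, and so $\E|e_{l'}|^2+\E\Theta^2\lesssim(l\delta)^2$. The variables $R,R'$ have bounded second moments by \eqref{mom}, and $|R-R'|\le|\zeta||e_{l'}|(R+R')$. By Cauchy--Schwarz, the block costs $O((l\delta)^\kappa)$. The sum over the blocks is $O((k\delta)^\kappa)$.
\end{proof}

\subsection{From $L^1$ to $L^q$}

\begin{lemma}\label{lem:besov}
Let $q\ge1$ satisfy $1-1/q<\kappa$. Let $0<\delta\le1$ and let $I$ be an arc with $|I|\ge\delta/n$. Let $G$ be a random function such that $\E|G(\theta)|\lesssim\delta^\kappa$ and $\E|G(\theta)-G(\theta')|\lesssim(nd)^\kappa$ on $I$. Then
\[
\E\|G\1_I\|_q\lesssim|I|\,\delta^{\kappa-1+1/q}.
\]
\end{lemma}

\begin{proof}
A step function whose steps have length $r$ satisfies $\|\cdot\|_q\le(nr)^{1/q-1}\|\cdot\|_1$. Divide $I$ into equal arcs of length comparable to $\delta/n$ and bisect them $j$ times. Let $G_j$ be obtained by averaging $G$ on each piece. Then $\E\|G_0\|_1\lesssim|I|\delta^\kappa$ and $\E\|G_{j+1}-G_j\|_1\lesssim|I|(2^{-j}\delta)^\kappa$. Therefore
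\[
\E\|G_0\|_q+\sum_{j\ge0}\E\|G_{j+1}-G_j\|_q\lesssim|I|\sum_{j\ge0}(2^{-j}\delta)^{\kappa-1+1/q}.
\]
Since $G_j\to G$ almost everywhere, the claim follows from Fatou's lemma.
\end{proof}

On a short arc we can now restart the recursion from a constant value. Let $t\le T$ and $m=\lfloor e^t\rfloor$, and let $I$ be an arc with left endpoint $\theta_I$. We define
\begin{equation}\label{restart}
R_I(\theta)=R^*_{m,n}\big((m+1)\theta-2\psi_t(\theta_I),\theta\big),\qquad\theta\in\bT .
\end{equation}
Thus $F_t(\theta_I)R_I(\theta)$ is what $F^*(\theta)$ becomes when $\varphi_m(e^{\i\theta})$ is replaced by $\varphi_m(e^{\i\theta_I})$. By rotating $(\alpha_j)_{j\ge m}$ and $e^{\i\eta}$, we see that the process $R_I$ is independent of $\F_t$.

\begin{lemma}\label{lem:restart}
Let $1-1/q<\kappa$. Then $\E\|F^*\|_q\lesssim1$, and $\E\|R_I\1_{I'}\|_q\lesssim|I'|$ for every arc $I'$ with $|I'|\ge1/n$. If $1/n\le|I|\le1/m$, then
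\[
\E\big\|\big(F^*-F_t(\theta_I)R_I\big)\1_I\big\|_q\lesssim|I|\,(m|I|)^{c}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:mod}, $R_I$ satisfies the same bound \eqref{mod} as $F^*$. The first two claims are then Lemma~\ref{lem:besov} with $\delta=1$. For $\theta\in I$, we pass from $F^*(\theta)$ to $F_t(\theta_I)R_I(\theta)$ in two moves. We first replace the initial phase, and the angles before step $m$, by $\theta_I$. We then shift the phase at step $m$ by $(m+1)(\theta-\theta_I)$. By Lemma~\ref{lem:mod}, each move costs $O((m|I|)^\kappa)$ in $L^1$. It remains to apply Lemma~\ref{lem:besov} with $\delta=m|I|$.
\end{proof}

\section{Brownian approximation}\label{sec:BM}

\subsection{Gaussian coupling}
Let $m_0\le u_0\le u_1$, $m=\lfloor u_0\rfloor$, $n=\lfloor u_1\rfloor$ and $1\le\Delta\le m$. Consider real numbers $\theta_l,\omega_l$ for $1\le l\le N$, with the indices divided into \emph{groups}. We assume that $|\theta_l-\theta_{l'}|\le\pi$ within a group, and that points of different groups are at distance at least $\Delta/m$ on $\bT$. Starting from $x_l(m)=y_l(u_0)=0$, define
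\begin{align*}
x_l(j+1)&=x_l(j)+\log\big(1-\alpha_je^{\i(\omega_l+(j+1)\theta_l-2\Im x_l(j))}\big),\\
\dd y_l(u)&=-\sqrt{2/(\beta u)}\;e^{\i(\omega_l+u\theta_l-2\Im y_l(u))}\,\dd Z^l_u .
\end{align*}
The $Z^l$ are complex Brownian motions with $\E|Z_u^l|^2=u$. They are equal within a group and independent for different groups. In particular, each $y_l(u_1)$ is a centred complex Gaussian variable of variance $\frac2\beta\log(u_1/u_0)$.

\begin{lemma}\label{lem:couple}
The $L^2$ Wasserstein distance between $(x_l(n))_{l\le N}$ and $(y_l(u_1))_{l\le N}$ is $O\big(N^2(n/m)^C\Delta^{-1/4}\big)$.
\end{lemma}

\begin{proof}
Let $M=\lceil m\Delta^{-1/2}\rceil$ and $k_r=(m+rM)\wedge n$. For independent centred vectors $V_r\in\bC^N$, consider the Euler scheme
\[
e_l(0)=0,\qquad e_l(r+1)=e_l(r)-\sqrt{2/(\beta k_r)}\;e^{\i(\omega_l-2\Im e_l(r))}V_{r,l}.
\]
We compare each system with such a scheme, and then compare the two schemes.

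We can write $\alpha_j=\frac{G_j}{|G_j|}(1-e^{-|G_j|^2/\beta_j})^{1/2}$, with independent standard complex Gaussians $G_j$. For $|b|=1$, the variable $\log(1-\alpha_jb)+\sqrt{2/(\beta j)}\,G_jb$ is then centred, with second moment $O(j^{-2})$. Take $V_{r,l}=\sum_{k_r\le j<k_{r+1}}G_je^{\i(j+1)\theta_l}$. Inside a block, $\E|x_l(j)-x_l(k_r)|^2\lesssim M/m$. By orthogonality of martingale increments, $\delta_r=\E|x_l(k_r)-e_l(r)|^2$ satisfies
\[
\delta_{r+1}\le\delta_r+C\,\frac{k_{r+1}-k_r}{k_r}\Big(\delta_r+\frac Mm\Big).
\]
By Gronwall's lemma, $\delta_r\lesssim(n/m)^C\Delta^{-1/2}$. By It\^o's isometry, the same bound holds between $y_l$ and the scheme driven by $V'_{r,l}=\int_{k_r}^{k_{r+1}}e^{\i u\theta_l}\dd Z^l_u$. Here the rounding of $u_0$ and $u_1$ adds $O((n/m)^C/m)$ to the squared error.

The vectors $V_r$ and $V'_r$ are circularly symmetric Gaussians. Their covariance matrices $\Sigma,\Sigma'$ differ entrywise by $O(m/\Delta)$. Indeed, within a group we compare a geometric sum with the corresponding integral, and the difference is $O(1)$. Between groups, we compare a geometric sum of size $O(m/\Delta)$ with zero. In operator norm, $\|\Sigma^{1/2}-\Sigma'^{1/2}\|^2\le\|\Sigma-\Sigma'\|$. So the two vectors can be coupled, independently for each $r$, with $\E|V_r-V'_r|^2\lesssim N^2m/\Delta$. There are $O(n/M)$ blocks. A last application of Gronwall's lemma bounds the mean square distance between the two schemes by $CN^2(n/m)^C\Delta^{-1/2}$ in each coordinate.
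\end{proof}

Take two points with $md\ge1$, placed in different groups, and suppose that $u_1\le3u_0$. Let $\Psi$ be bounded by $1$ and $\Lambda$-Lipschitz, with $\Lambda\ge1$. By \eqref{mom}, all the exponential moments involved are bounded. Hence Lemma~\ref{lem:couple} and H\"older's inequality give, for the terminal values,
\begin{equation}\label{step}
\E\Big[\Psi(x_1,x_2)\prod_{l=1,2}\frac{|e^{\zeta x_l}|}{\E|e^{\zeta x_l}|}\Big]
=\E\Big[\Psi(y_1,y_2)\prod_{l=1,2}\frac{|e^{\zeta y_l}|}{\E|e^{\zeta y_l}|}\Big]+O\big(\Lambda(md)^{-1/4}\big),
\end{equation}
where $y_1,y_2$ are independent. For a single point, the error is $O(\Lambda m^{-1/4})$.

We use \eqref{step} with $\Psi=1$ on the dyadic blocks after step $1/d$, where the errors are summable. Before step $1/d$ we use Cauchy--Schwarz and \eqref{mom}. This gives, for $m_0\le m\le n$ and all initial phases,
\begin{equation}\label{two}
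\E\big[R_{m,n}(\omega,\theta)R_{m,n}(\omega',\theta')\big]\lesssim1+(md)^{-2}.
\end{equation}

\subsection{Barriers; first and second moments}
We fix a grid $\cT\subset[L,T]$ with $O(T^{101})$ points and gaps at most $T^{-100}$. It contains $L$, $T$, and the boundedly many other times named in a given argument. We write
\[
\uH[u,u']=\min\{H_v:v\in\cT\cap[u,u']\},\qquad Y_u=(H_u,\psi_u).
\]
The Gaussian counterpart of $Y(\theta)$ is defined as follows. Let $y$ be a complex Brownian motion of variance $2/\beta$ per unit time, and weight its law by the martingale $|e^{\zeta y_u}|e^{-\lambda^2u}$. The \emph{Brownian model} is the process with increments $\big((1+\lambda^2)\dd u-\Re(\zeta\dd y),\Im\dd y\big)$ under this weighted law. It has independent increments. Its first coordinate is a Brownian motion with drift $\varepsilon$ and variance $2\lambda^2$, and its second coordinate has variance $1/\beta$.

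\begin{definition}
Let $s,t\in\cT$ with $t-s\ge1$. A functional $\Xi$ of $(Y_u)_{s\le u\le t}$ is \emph{admissible} if it is a product of boundedly many factors of the following kinds:
\begin{itemize}
\item $\1\{\uH[u,u']\ge x\}$ or $\1\{\uH[u,u']<x\}$, with $u'-u\ge1$;
\item $\1\{H_t\le x\}$;
\item a complex function of $Y_t$ whose supremum and Lipschitz constant are $O(1)$.
\end{itemize}
We denote by $\widehat\Xi(y)$ its expectation in the Brownian model started from $y$ at time $s$, with the minima taken in continuous time.
\end{definition}

\begin{proposition}\label{prop:LLN}
\textup{(a)} If $\Xi$ is admissible, then at every point $\theta$,
\[
\E_s[F_t\,\Xi(Y)]=F_s\big(\widehat\Xi(Y_s)+O(T^{-20})\big).
\]
\textup{(b)} For $x\in\mathbb R$, let $A(\theta)=F_t(\theta)\1\{\uH[s,t](\theta)\ge x\}$. Then
\[
\E[A(\theta)A(\theta')]\lesssim e^{-x}\big(e^s+d^{-1}\wedge e^t\big).
\]
\textup{(c)} Let $\nu$ be a deterministic measure with $\nu(I)\lesssim|I|+e^{-t}$ for all arcs $I$. Let $\Xi_\theta$ be admissible, uniformly in $\theta$, and suppose that $\Xi_\theta$ vanishes unless $\uH[s,t]\ge L$. Then
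\[
\int F_t(\theta)\,\Xi_\theta(Y(\theta))\,\nu(\dd\theta)=\int F_s(\theta)\,\widehat\Xi_\theta(Y_s(\theta))\,\nu(\dd\theta)+O_*(T^{-10}).
\]
\end{proposition}

The increments of $Y(\theta)$ after time $s$ are independent of $\F_s$. So (a) holds with any starting value, and also for a restarted recursion.

\begin{proof}
We first consider bounded functions $\Xi,\Xi'$ of the values of the path on the grid, which are $O(T^{20})$-Lipschitz for the supremum norm. For $u\in\cT\cap[s,t]$, let $\Xi_{(u)}$ be the expectation of $\Xi$ when the given path is continued after time $u$ by the Brownian model. It has the same bounds as $\Xi$. Suppose that $e^sd\ge2$, and consider
\[
\E_s\big[F_u(\theta)F_u(\theta')\,\Xi_{(u)}(Y(\theta))\,\Xi'_{(u)}(Y(\theta'))\big].
\]
By \eqref{step}, \eqref{mom} and \eqref{two}, this changes by $O(T^{20}(e^sd)^{-1/4})F_s(\theta)F_s(\theta')$ from one grid time to the next. We sum over the grid, and argue in the same way for one point. This gives
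\begin{align}
\E_s[F_t\Xi]&=F_s\big(\Xi_{(s)}+O(T^{121}e^{-s/4})\big),\label{onept}\\
\big|\operatorname{Cov}_s\big(F_t(\theta)\Xi(Y(\theta)),F_t(\theta')\Xi'(Y(\theta'))\big)\big|&\lesssim T^{121}(e^sd)^{-1/4}F_s(\theta)F_s(\theta'),\label{twopt}
\end{align}
where $\operatorname{Cov}_s$ is the covariance given $\F_s$.

(a) Replace each indicator by a smaller Lipschitz function, which differs from it only within $T^{-20}$ of its level. The error is dominated by a Lipschitz functional, supported where one of the minima, or $H_t$, is within $2T^{-20}$ of its level. In the Brownian model, the grid minima and the continuous minima differ by at most $T^{-40}$ outside an event of probability $O(e^{-T})$. The continuous minima and $H_t$ have bounded densities (Appendix~\ref{A:BM}). So (a) follows from \eqref{onept}, applied to the smoothed functional and to the error. This also shows that the smoothing changes $F_t\Xi$ by $O(T^{-20})$ in $L^1$.

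(b) Let $u$ be the first time of $\cT\cap[s,t]$ with $u\ge\log(1/d)$, and let $u=t$ if there is none. By \eqref{two},
\[
\E[A(\theta)A(\theta')]\lesssim\E\big[F_u(\theta)F_u(\theta')\1\{H_u(\theta')\ge x\}\big]\le e^{u-x}.
\]

(c) By the proof of (a), we may smooth $\Xi_\theta$, and it suffices to bound the variance of the left side given $\F_s$. Put $d_0=e^{L/2-s}$. By \eqref{twopt}, the pairs with $d\ge d_0$ contribute at most $CT^{121}e^{-L/8}(\int F_s\dd\nu)^2$, and $\E\int F_s\dd\nu\lesssim1$.

For the other pairs, take $x=L$ in (b). Their covariance is at most a constant times $\E_s[A(\theta)A(\theta')]+\E_sA(\theta)\,\E_sA(\theta')$, and the last product is at most $F_s(\theta)e^{s-L}$. So their contribution has expectation
\[
\lesssim e^{-L}\iint_{d<d_0}\big(e^s+d^{-1}\wedge e^t\big)\dd\nu\,\dd\nu\lesssim e^{-L}(e^{L/2}+T).
\]
Hence the conditional standard deviation has expectation $O(e^{-cL})$.
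\end{proof}

The next lemma provides a weak barrier at no cost.

\begin{lemma}\label{lem:low}
The event $\Omega=\{\sup_tW_t(\bT)\le T^{10}\}$ satisfies $\P[\Omega^c]\le T^{-10}$. For every $A>0$ there is $K>0$ such that, for $t\in\cT$ and $\theta\in\bT$,
\[
\E\big[\1_\Omega\,F_t(\theta)\,\1\{\uH[L,t](\theta)<-K\log T\}\big]\lesssim T^{-A}.
\]
\end{lemma}

\begin{proof}
The first claim is the maximal inequality. Let $u\in\cT$, and let $I$ be the arc of length $e^{-u}T^{-K/2}$ that starts at $\theta$. Suppose that $W_u(\bT)\le T^{10}$ and $H_u(\theta)<-K\log T$. If $K$ is large, the average of $F_u$ over $I$ is then at most $F_u(\theta)/2$. So on this event, which belongs to $\F_u$,
\[
F_u(\theta)\le\frac2{|I|}\int_I|F_u(\theta)-F_u(\theta')|\dd\theta' .
\]
By \eqref{mod}, the right side has expectation $O(T^{-K\kappa/2})$. We use the martingale property between $u$ and $t$, and sum over $u$.
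\end{proof}

\section{Critical convergence; Proof of Theorem~\ref{thm:crit}}\label{sec:crit}

\subsection{Proof of Proposition~\ref{prop:der}}\label{sec:der}
We treat a critical and a nearly critical exponent together. Let
\[
\varepsilon\in\{0,T^{-1/3}\},\qquad \zeta=\sqrt{1-\varepsilon}\,\sigma,\qquad T^{1/40}\le t\le T^{1/10}.
\]
Put $e_T=(\pi T)^{-1/2}$ if $\varepsilon=0$, and $e_T=\varepsilon$ otherwise. In this subsection $F,H,W$ refer to $\zeta$, while $D_t$ always refers to $\sigma$. We claim that
\begin{equation}\label{WD}
e_T^{-1}W_T(f)=D_t(f)+O_*(T^{-c}).
\end{equation}

Take $K$ from Lemma~\ref{lem:low} with $A=10$. By Proposition~\ref{prop:LLN}(a), \eqref{B1} and \eqref{Flog},
\[
\E\big[F_t\1\{\uH[L,t]\ge-K\log T\}\big]\lesssim t^{-1/2}\,\E\big[F_L(|H_L|+K\log T)\big]\lesssim Lt^{-1/2}.
\]
Together with Lemma~\ref{lem:low}, this gives
\begin{equation}\label{Wsmall}
W_t(\bT)=O_*(Lt^{-1/2}).
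\end{equation}
We split $W_T(f)$ according to the value of $\uH[t,T]$. The part where it is below $-K\log T$ is $O_*(T^{-10})$. By Proposition~\ref{prop:LLN}(a) and \eqref{B1}, the part where it lies in $[-K\log T,L)$ has conditional expectation $O(Le_TW_t(\bT))$ given $\F_t$. Thus
\begin{equation}\label{nobar}
e_T^{-1}\int F_T\1\{\uH[t,T]<L\}\dd\theta=O_*(L^2t^{-1/2}).
\end{equation}
By Proposition~\ref{prop:LLN}(c), the remaining part is
\[
\int fF_t\,\Pi_{T-t}(H_t-L)\frac{\dd\theta}{2\pi}+O_*(T^{-10}),
\]
where $\Pi$ is the survival probability of Appendix~\ref{A:BM}. The set $\{H_t>t\}$ is negligible, since by \eqref{Fmom}
\begin{equation}\label{high}
\E[F_t\1\{H_t>t\}]\le\E F_t^{1/2}\lesssim e^{-ct}.
\end{equation}
On its complement we use \eqref{B3}, and then \eqref{Wsmall} to remove the shift by $L$. We find
\[
e_T^{-1}W_T(f)=\int fF_t\,(H_t^+\wedge t)\frac{\dd\theta}{2\pi}+O_*(T^{-c}).
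\]
Now $F_t(H_t^+\wedge t)$ is a $(t+1)$-Lipschitz function of $F_t$. By \eqref{Flog}, the derivative of $F_t$ with respect to $\lambda$, along $\zeta=\lambda\sigma$, has $L^1$ norm $O(t)$. So replacing $\zeta$ by $\sigma$ costs $O(\varepsilon t^2)=O(T^{-c})$. This proves \eqref{WD}.

Next, let $\varepsilon=T^{-1/3}$ and $u\ge T$. Markov's inequality and \eqref{Fmom}, with $r=1+c\varepsilon$, give
\begin{equation}\label{chern}
\E[F_u\1\{H_u<\varepsilon u/2\}]\lesssim e^{-c\varepsilon^2u}.
\end{equation}
Here $\varepsilon^2u\ge u^{1/3}$. A Brownian motion with drift $\varepsilon$, started above $\varepsilon u/2$, stays above $(\log2u)^2$ with probability $1-O(e^{-c\varepsilon^2u})$. We apply Proposition~\ref{prop:LLN} on $[u,2u]$, with $2u$ in the role of $T$. Part (c) handles the paths that respect this barrier and part (a) the others. This yields $W_{2u}(f)-W_u(f)=O_*(u^{-10})$. We sum over $u=2^jT$ and use \eqref{mart} and \eqref{WD}, to obtain
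\[
\varepsilon^{-1}\mu^{\zeta}(f)=D_t(f)+O_*(T^{-c}),\qquad T^{1/40}\le t\le T^{1/10}.
\]
The left side does not depend on $t$. Hence $D_t(f)-D_{t'}(f)=O_*(t^{-c})$ for $t\le t'\le t^4$. It follows that $D_t(f)$ converges in probability, with error $O_*(t^{-c})$, and that $\varepsilon^{-1}\mu^\zeta(f)$ has the same limit. Since $f$ is arbitrary, this proves \eqref{crit}. The claim about $W_t$ is \eqref{WD} with $\varepsilon=0$. \qed

\subsection{Convergence for the characteristic polynomial}
We now prove Theorem~\ref{thm:crit}. The case $\gamma=0$ is trivial, so let $\zeta=\gamma\ne0$ be fixed, with $T=\log n$ and $t=T^{1/10}$. Put $a_T=1$ if $\lambda<1$ and $a_T=\sqrt{\pi T}$ if $\lambda=1$. By \eqref{mart} and Proposition~\ref{prop:der}, $a_TW_T$ has the announced limit. It remains to show that the factor $\kk(\eta+\varpi_n)$ can be replaced by its mean.

As in \cite{LN}, we average over $\eta$. For any $g\in L^1(\bT)$, the $\eta$-average of $a_T\int F_T|g(\eta+\varpi_n)|\dd\theta$ equals $a_TW_T(\bT)\int|g|$, and $a_TW_T(\bT)$ is tight. So we may approximate $\kk$ by trigonometric polynomials. It then suffices to prove that, for each integer $j\ne0$,
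\[
a_T\int fF_T\,e^{\i j\varpi_n}\dd\theta\to0\quad\text{in probability}.
\]
We may insert the indicator of $\{\uH[t,T]\ge L\}$. For $\lambda=1$ this follows from \eqref{nobar}. For $\lambda<1$ it follows from Proposition~\ref{prop:LLN}(a) and from \eqref{chern}, which also holds for fixed $\varepsilon>0$ and $u=t$.

Now apply Proposition~\ref{prop:LLN}(c) to $\Xi_\theta=f(\theta)e^{\i j((n+1)\theta-2\psi_T)}\1\{\uH[t,T]\ge L\}$. In the Brownian model, dropping the barrier on $[T-L,T]$ costs $O(L/T)$ by \eqref{B2}. The increment of $\psi$ on that interval then contributes an independent factor, whose mean has modulus $e^{-2j^2L/\beta}$. So $\widehat\Xi_\theta=O(L/T)$, and the integral with the barrier is $O_*(L/T)$. Since $a_TL/T\to0$, the proof is complete. \qed

\section{Supercritical convergence; Proof of Theorem~\ref{thm:super}}\label{sec:super}

\subsection{Main steps}\label{sec:steps}
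From now on $\zeta=\sigma=\gamma/p$, so that $\lambda=1$, and we write $\D=\D^\sigma$. The assumption $\Re\gamma>-1$ says exactly that $1-1/p<1+\Re\sigma$. We can therefore choose $p'>p$ and $\kappa$ such that
\[
1-1/p'<\kappa<\min(1,1+\Re\sigma).
\]
The results of Section~\ref{sec:reg} then apply with $q=p$ and with $q=p'$. The theorem rests on the following estimate.

\begin{proposition}\label{prop:main}
There is a function $\fc(\ell)$, defined for large $\ell$ and depending only on $(\beta,\gamma)$, such that $\ell^{-4}\lesssim\fc(\ell)\lesssim\ell^2$ and the following holds. Fix a Lipschitz function $f>0$. Let $T=\log n$ be large, let $s\in[T^{-1},1]$ and $\ell\in[L^{20},T^{1/10}]$, and let $\xi\in[0,1]$ be measurable with respect to $\F_{T/2}$ and $\eta$. Then
\[
\mathrm{Err}:=\E\big[\xi\exp\big(-\|sT^{3/2}fF^*\|_p^p\big)\big]-\E\big[\xi\exp\big(-s\fc(\ell)\D(f)\big)\big]
\]
satisfies
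\[
-C(1+s\fc(\ell))T^{-c}-CL^3\ell^{-2/5}\le\mathrm{Err}\le C(1+s\fc(\ell))T^{-c}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $\mathcal L(x)=\E e^{-x\D(\bT)}$. By \eqref{crit}, $\mathcal L$ is decreasing, $1-\mathcal L(x)\lesssim\sqrt x$, and $|\mathcal L(x)-\mathcal L(x')|\gtrsim|x-x'|$ on $[0,1]$. We first take $f=\xi=1$.

\emph{The constant converges.} Let $\ell\le\ell'\le\ell^2$, with $\ell$ large. Choose $n=\lceil\exp(\ell^{20})\rceil$ and $s=(1+\fc(\ell)+\fc(\ell'))^{-1}$. Proposition~\ref{prop:main} applies to both $\ell$ and $\ell'$, and the first term of $\mathrm{Err}$ is the same in the two cases. Hence $s|\fc(\ell)-\fc(\ell')|\lesssim\ell^{-c}$, which gives
\[
|\log(1+\fc(\ell))-\log(1+\fc(\ell'))|\lesssim\ell^{-c}.
\]
Summing along $\ell,\ell^2,\ell^4,\dots$, we obtain $\fc(\ell)=\fc_\infty+O(\ell^{-c})$ for some $\fc_\infty\in[0,\infty)$.

\emph{The limit is positive.} Let $u_n=1-\E\exp(-\|T^{3/2}F^*\|_p^p)$ and take $s=1$. The upper bound on $\mathrm{Err}$, with $\ell=L^{20}$, gives
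\[
u_n\ge1-\mathcal L(\fc(L^{20}))-O(T^{-c})\gtrsim L^{-80}.
\]
If $\fc_\infty$ were zero, the lower bound on $\mathrm{Err}$, with $\ell=T^{1/10}$, would give $u_n\lesssim T^{-c}$. This is a contradiction, so $\fc_\infty>0$.

\emph{Conclusion.} By \eqref{mom} and \eqref{charpoly}, $n^{-1}\E|\X_{n+1}^\sigma(1)|$ has a positive limit. So $M_{n+1}(f^p)=r_n\|T^{3/2}fF^*\|_p^p$, where the deterministic numbers $r_n$ converge to some $r\in(0,\infty)$. Proposition~\ref{prop:main} with $\ell=T^{1/10}$ now gives the theorem, with $C_\star=r^{1/p}\fc_\infty$, when the test function is positive and Lipschitz and $\xi$ depends on $\eta$ and finitely many $\alpha_j$. In particular, $M_n(\bT)$ is tight. The general case follows by approximating $f$ uniformly and $\xi$ in $L^1$. Finally, convergence of Laplace functionals implies convergence in law of random measures \cite{Kal}.
\end{proof}

The rest of this section proves Proposition~\ref{prop:main}. We use the parameters
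\[
t_0=T^{1/10},\qquad m=\lfloor e^{T-\ell}\rfloor,\qquad b=\ell^{1/10},\qquad\rho=e^{-\sqrt b},\qquad J=\lfloor e^\ell\rfloor,\qquad w=J\rho/n .
\]
Note that $mw\asymp\rho$ and $e^\ell=n^{o(1)}$. Since $\sqrt b\ge L$, both $\rho^c$ and $\rho^{-C}e^{-b}$ are smaller than any power of $1/T$. We also put
\[
y(\theta)=sT^{3/2}f(\theta),\qquad\cE(x)=1-e^{-x^p}.
\]
Then $0\le\log y\le b$. The function $\cE$ is Lipschitz, and $\cE(x)\le1\wedge x$.

We choose a deterministic family of arcs $I=[\theta_I,\theta_I+w)$, called \emph{windows}, at distance at least $\rho w$ from one another. They are arranged in \emph{groups} of diameter at most $n^{-1/2}$, and different groups are at distance at least $n^{-2/3}$. This can be done so that the uncovered set has measure $O(\rho)$. On each window we restart the recursion at time $T-\ell$, as in \eqref{restart}, and we set
\[
Z_I=\|R_I\1_I\|_p,\qquad h_I=H_{T-\ell}(\theta_I)-\log y(\theta_I),\qquad y_I=y(\theta_I)F_{T-\ell}(\theta_I)=ne^{-\ell-h_I}.
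\]
A window is \emph{good} if
\[
\uH[t_0,T-\ell](\theta_I)\ge\log y(\theta_I)+b\qquad\text{and}\qquad h_I\le\ell .
\]
Let $\mathcal N=\big(\sum_{I\text{ good}}(y_IZ_I)^p\big)^{1/p}$. The argument has four parts.
\begin{itemize}[leftmargin=*]\setlength\itemsep{.3em}
\item Section~\ref{sec:good} replaces $\|yF^*\|_p$ by $\mathcal N$.
\item Section~\ref{sec:local} studies one window, defines $\fc(\ell)$ and bounds it.
\item Section~\ref{sec:poisson} shows that the good windows contribute almost independently.
\item Section~\ref{sec:int} computes the resulting Poisson intensity.
\end{itemize}

\subsection{Reduction to the good windows}\label{sec:good}

\begin{lemma}\label{lem:good}
We have $(\mathcal N-\|yF^*\|_p)^+=O_*(T^{-1})$ and $\|yF^*\|_p-\mathcal N=O_*(L^3\ell^{-2/5})$.
\end{lemma}

\begin{proof}
Let $U$ be the union of the good windows. By Lemma~\ref{lem:restart} and the triangle inequality,
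\[
\E\big|\|yF^*\1_U\|_p-\mathcal N\big|\lesssim T^{3/2}(\rho^c+w).
\]
This proves the first claim. For the second, we must bound $T^{3/2}\|F^*\1_{U^c}\|_p$.

Call a random set $S$ \emph{negligible} if $\|F^*\1_S\|_p=O_*(T^{-5})$. By H\"older's inequality, $\|F^*\1_S\|_p\le\|F^*\1_S\|_1^{\vartheta}\|F^*\|_{p'}^{1-\vartheta}$ for some $\vartheta\in(0,1)$. Also $\E\|F^*\|_{p'}\lesssim1$. So, if $A$ is a large enough constant, $S$ is negligible whenever
\begin{equation}\label{negl}
\E\Big[\1_\Omega\int_SF^*\dd\theta\Big]\lesssim T^{-A}.
\end{equation}
Divide $\bT$ into $n$ equal arcs $Q$, called \emph{cells}, with left endpoints $\theta_Q$. The following sets are negligible.
\begin{enumerate}[leftmargin=*]\setlength\itemsep{.3em}
\item The set not covered by the windows. It satisfies \eqref{negl} because $\E F^*=1$.
\item The set $\{\uH[L,T]<-K\log T\}$, for $K$ large, by Lemma~\ref{lem:low}.
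\item The set of $\theta$ in a window $I$ such that $|H_u(\theta)-H_u(\theta_I)|>1$ for some grid time $u\le T-\ell$. Likewise, the set of $\theta$ in a cell $Q$ such that $|H_u(\theta)-H_u(\theta_Q)|>1$ for some grid time $u\le T-L$. Indeed, $|H_u(\theta)-H_u(\theta')|>1$ implies $F_u(\theta)\lesssim|F_u(\theta)-F_u(\theta')|$. By \eqref{mod} and the martingale property, the left side of \eqref{negl} is $O(T^{101}e^{-\kappa L})$.
\item The set $S=\{F^*<nT^{-A}\}$, because $\|F^*\1_S\|_p^p\le T^{-A(p-1)}\int F^*\dd\theta$.
\item The set where $F^*\ge nT^{-A}$ and $H_{T-r}\ge r-1$, for $r=\ell$ or $r=L$. On it, $F^*/F_{T-r}\ge T^{-A}e^{2r-1}$. For small $\delta>0$, \eqref{mom} gives $\E_{T-r}(F^*/F_{T-r})^{1+\delta}\lesssim e^{(\delta+\delta^2)r}$. By Markov's inequality, the left side of \eqref{negl} is $O(T^{A\delta}e^{-(\delta-\delta^2)r})$.
\end{enumerate}
Suppose that $\theta\in U^c$ lies in none of these sets. By (4) and (5), we have $H_{T-\ell}(\theta)<\ell-1$ and $H_{T-L}(\theta)<L-1$. By (3), its window has $h_I\le\ell$. So the window must violate the barrier. By (2) and (3), the following event then holds at the endpoint $\theta_Q$ of the cell containing $\theta$:
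\[
\A=\big\{\uH[L,T-L]\ge-L,\quad \uH[t_0,T-\ell]<3b,\quad H_{T-L}\le L\big\}.
\]
This event belongs to $\F_{T-L}$. We apply Lemma~\ref{lem:restart} to the cells, at time $T-L$, and use rotation invariance:
\[
\E\sum_Q\1_{\A(\theta_Q)}\|F^*\1_Q\|_p\lesssim\E[F_{T-L}(0)\1_{\A(0)}]+e^{-cL}.
\]
Finally, we use Proposition~\ref{prop:LLN}(a) and \eqref{B5}, with $\tau_1=t_0-L$, $\tau_2=T-\ell-t_0$ and $\tau_3=\ell-L$. Since $\tau_1,\tau_3\gtrsim\ell$, and by \eqref{Flog},
\[
\E[F_{T-L}\1_\A]\lesssim\E[F_L(|H_L|+L)]\,\frac{bL^2}{T^{3/2}\ell^{1/2}}+T^{-20}\lesssim T^{-3/2}L^3\ell^{-2/5}.\qedhere
\]
\end{proof}

\subsection{One window}\label{sec:local}
We first discretize $R_I$. Let $\tilde\kk$ be the convolution of $\kk$ with the triangular probability density on $[-\rho,\rho]$. Its supremum is $O(\rho^{-1})$ and its Lipschitz constant is $O(\rho^{-2})$. Let $\tilde R_I$ be $R_I$ with the last factor $\kk$ replaced by $\tilde\kk$. This is an average of $R_I$ over shifts of $\eta$. So $\tilde R_I$ obeys the same bound \eqref{mod} as $R_I$, and $\E|\tilde R_I-R_I|\lesssim\rho^\kappa$.

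Let $Z_I^\sharp$ be the $\|\cdot\|_p$ norm of the step function that samples $\tilde R_I$ on $I$ with mesh $\rho/n$:
\begin{equation}\label{Zsharp}
Z_I^\sharp=\frac1n\Big(\rho\sum_{0\le j<J}\tilde R_I(\theta_I+j\rho/n)^p\Big)^{1/p}.
\end{equation}
We apply Lemma~\ref{lem:besov}, with $\delta=\rho$, to the difference between $R_I$ and this step function on each mesh interval. Together with Lemma~\ref{lem:restart}, this gives
\begin{equation}\label{ZZ}
\E Z_I\lesssim w,\qquad\E|Z_I-Z_I^\sharp|\lesssim w\rho^c.
\end{equation}

We now describe a model for $nZ_I^\sharp$ that does not involve $n$. For $x\in\mathbb R$, let $V^x$ solve
\[
\dd V^x_v=-\sqrt{2/(\beta v)}\;e^{\i(xv-2\Im V_v^x)}\dd Z_v,\qquad v\in[e^{-\ell},1],\qquad V^x_{e^{-\ell}}=0 .
\]
The complex Brownian motion $Z$ is the same for all $x$ and is independent of $\eta$. Define
\[
\mathcal Z_\ell=\Big(\rho\sum_{0\le j<J}\Big[e^{-\ell}\,|e^{\sigma V_1^{j\rho}}|\;\tilde\kk\big(\eta+j\rho-2\Im V_1^{j\rho}\big)\Big]^p\Big)^{1/p},
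\]
and
\begin{equation}\label{cdef}
\Lambda_\ell(h)=\frac{\E\,\cE(e^{-\ell-h}\mathcal Z_\ell)}{J\rho\,e^{-\ell-h}},\qquad\fc(\ell)=\sqrt\pi\int_b^\ell(h-b)\Lambda_\ell(h)\dd h .
\end{equation}
These quantities depend only on $\ell,\beta,\gamma$.

\begin{lemma}\label{lem:local}
The function $\Lambda_\ell$ is bounded and Lipschitz, uniformly in $\ell$. For $h\in\mathbb R$ and $y_*=ne^{-\ell-h}$,
\begin{equation}\label{local}
\E\big[\cE(y_*Z_I)\,\big|\,\F_{T-\ell},\eta\big]=wy_*\big(\Lambda_\ell(h)+O(\rho^c)\big).
\end{equation}
\end{lemma}

\begin{proof}
We start with the unconditional expectation. By rotation invariance, we may assume that $\theta_I=0$ and $\psi_{T-\ell}(\theta_I)=0$. Apply Lemma~\ref{lem:couple} to the points $j\rho/n$, taken as a single group, with $\Delta=m$, and substitute $u=nv$. The number of points, the Lipschitz constant of $\tilde\kk$ and the relevant exponential moments are all $n^{o(1)}$. So there is a coupling with $\E|nZ_I^\sharp-\mathcal Z_\ell|\le n^{-1/5}$. With \eqref{ZZ}, this gives \eqref{local} without the conditioning.

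It also gives $\E\mathcal Z_\ell\lesssim J\rho$ for all large $\ell$, by taking $n=\lceil\exp(\ell^{10})\rceil$. The function $\cE(x)/x$ and its derivative with respect to $\log x$ are bounded. The claims about $\Lambda_\ell$ follow.

It remains to show that the value of $\eta$ hardly matters. Condition on $\F_{T-\ell}$ and write $R_I(\theta;\eta)$. The substitution $\alpha_j\to\alpha_je^{\i(j+1)\delta}$, for $j\ge m$, shows that
\[
\big(R_I(\theta+\delta;\eta)\big)_\theta\law\big(R_I(\theta;\eta+(n+1)\delta)\big)_\theta
\]
for all fixed $\eta$ and $\delta$. Thus any change of $\eta$ amounts to a translation by less than $2\pi/n$. Let $I^-\subset I\subset I^+$ be obtained by moving the endpoints of $I$ by $2\pi/n$. For every $\eta'$, the left side of \eqref{local} lies between the two quantities $\E_{T-\ell}\,\cE(y_*\|R_I(\cdot\,;\eta')\1_{I^\pm}\|_p)$. We average over $\eta'$. The two resulting bounds also enclose the unconditional expectation. By Lemma~\ref{lem:restart}, they differ by $O(y_*/n)$, which is $O(wy_*\rho)$.
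\end{proof}

In particular $\fc(\ell)\lesssim\ell^2$. The next lemma gives the lower bound $\fc(\ell)\gtrsim\ell^{-4}$.

\begin{lemma}\label{lem:lower}
For large $\ell$ and $h\in[b+1,b+2]$, we have $\Lambda_\ell(h)\gtrsim\ell^{-4}$.
\end{lemma}

\begin{proof}
Take $n=\lceil\exp(\ell^{10})\rceil$, a window $I$, and $y_*=ne^{-\ell-h}$. For $t\in[T-\ell,T]$, let $R_t(\theta)$ be the normalized factor of the restarted recursion between the times $T-\ell$ and $t$. Then $R_I=R_T\,\kk_\theta$, where $\kk_\theta$ denotes the last factor. Define $H'$ by $y_*R_t=e^{t-H'_t}$, so that $H'_{T-\ell}=h$. Choose $c_1>0$ with $\P[\kk(\eta)\ge c_1]\ge1/2$. Let
\[
S=\big\{\theta\in I:\ \uH'[T-\ell,T]\ge0,\ H'_T\le1,\ \kk_\theta\ge c_1\big\},\qquad X=\int_Sy_*R_T\dd\theta .
\]
Then $X\le n|S|$, while $(y_*Z_I)^p=n\int_I(e^{-H'_T}\kk_\theta)^p\dd\theta\gtrsim n|S|$. Hence $\cE(y_*Z_I)\gtrsim1\wedge X$.

By Proposition~\ref{prop:LLN}(a) and \eqref{B4}, we have $wy_*\ell^{-3/2}\lesssim\E X\le wy_*$. The proof of Proposition~\ref{prop:LLN}(b) applies to $y_*R_t$, which has mean $y_*$, because \eqref{two} allows arbitrary initial phases. Since $w\le e^{\ell-T}$, it gives
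\[
\E X^2\lesssim y_*\iint_{I^2}(d^{-1}\wedge n)\dd\theta\dd\theta'\lesssim wy_*\ell .
\]
By Cauchy--Schwarz, $\E[1\wedge X]\ge(\E X)^2/(\E X+\E X^2)\gtrsim wy_*\ell^{-4}$. The claim follows from \eqref{local}, since $\rho^c=o(\ell^{-4})$.
\end{proof}

\subsection{Poisson approximation}\label{sec:poisson}
Write $\E'=\E[\,\cdot\,|\F_{T-\ell},\eta]$ and
\[
\mathcal I=\sum_{I\text{ good}}wy_I\Lambda_\ell(h_I).
\]

\begin{lemma}\label{lem:poisson}
We have $\E'\exp(-\mathcal N^p)=e^{-\mathcal I}+O_*(T^{-1})$.
\end{lemma}

\begin{proof}
All sums in this proof are over good windows. Put $x_I=y_IZ_I^\sharp$. Since $\E\sum wy_I\lesssim T^{3/2}$, \eqref{ZZ} gives
\begin{equation}\label{sharp}
\E\sum|x_I-y_IZ_I|\lesssim T^{3/2}\rho^c .
\end{equation}
So we may replace $\mathcal N^p$ by $\sum x_I^p$. For a group $\mathfrak a$, let $X_{\mathfrak a}=(\sum_{I\in\mathfrak a}x_I^p)^{1/p}$ and $u_{\mathfrak a}=\E'\cE(X_{\mathfrak a})$.

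\emph{Different groups.} A good window has $wy_I\gtrsim\rho e^{-\ell}$. By Markov's inequality, there are at most $e^{3\ell}$ good windows, outside an event of probability $O(e^{-\ell})$. We apply Lemma~\ref{lem:couple}, conditionally, to the mesh points of these windows, with $N\le e^{4\ell}$ and $\Delta=mn^{-2/3}$. The Wasserstein distance is at most $n^{-1/12+o(1)}$. Good windows have $y_I\le n$. So, as in the proof of Lemma~\ref{lem:local}, the $X_{\mathfrak a}$ can be coupled with conditionally independent variables, with a total $L^1$ error of at most $n^{-1/13}$. Therefore
\[
\E'\exp\Big(-\sum x_I^p\Big)=\prod_{\mathfrak a}(1-u_{\mathfrak a})+O_*(e^{-\ell}).
\]

\emph{Within a group.} We use the elementary bounds
\[
\Big|\prod_{\mathfrak a}(1-u_{\mathfrak a})-e^{-\sum u_{\mathfrak a}}\Big|\le\sum_{\mathfrak a}u_{\mathfrak a}^2,\qquad
0\le\sum_{I\in\mathfrak a}\cE(x_I)-\cE(X_{\mathfrak a})\le\sum_{I\ne I'\in\mathfrak a}x_Ix_{I'} .
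\]
By \eqref{Zsharp}, $Z_I^\sharp$ is at most $C(n\rho)^{-1}$ times a sum of $J$ factors $R_{m,n}$. Points of different windows satisfy $md\gtrsim\rho^2$. Hence, by \eqref{two},
\[
\E'Z_I^\sharp\lesssim\rho^{-2}w,\qquad\E'[Z_I^\sharp Z^\sharp_{I'}]\lesssim\rho^{-8}w^2\quad(I\ne I').
\]
It follows that
\[
\Big|\prod_{\mathfrak a}(1-u_{\mathfrak a})-\exp\Big(-\sum\E'\cE(x_I)\Big)\Big|\lesssim\rho^{-8}\sum_{\mathfrak a}\sum_{I,I'\in\mathfrak a}w^2y_Iy_{I'} .
\]
We bound the right side by Proposition~\ref{prop:LLN}(b) on $[t_0,T-\ell]$, with $x=b$. Within a group, $e^{t_0}\le d^{-1}\wedge m$, where $d$ is the distance between $\theta_I$ and $\theta_{I'}$. So its expectation is
\[
\lesssim\rho^{-8}T^3e^{-b}\sum_{\text{all }I,I'}w^2(d^{-1}\wedge m)\lesssim\rho^{-8}T^4e^{-b}\lesssim T^{-1}.
\]

Finally, \eqref{sharp} and Lemma~\ref{lem:local} give $\sum\E'\cE(x_I)=\mathcal I+O_*(T^{3/2}\rho^c)$.
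\end{proof}

\subsection{The intensity; proof of Proposition~\ref{prop:main}}\label{sec:int}
We apply Proposition~\ref{prop:LLN}(c) on $[t_0,T-\ell]$, with $\nu=\sum_Iw\delta_{\theta_I}$, where the sum is over all windows. The functional is $f(\theta_I)\Lambda_\ell(h_I)\1\{I\text{ good}\}$, which is admissible by Lemma~\ref{lem:local}. Let $\tau=T-\ell-t_0$ and $b'(\theta)=b+\log y(\theta)\le2b$. In terms of the kernel \eqref{B4},
\[
\mathcal I=sT^{3/2}\int fF_{t_0}\Big(\int_b^\ell q_\tau(H_{t_0}-b',h-b)\,\Lambda_\ell(h)\dd h\Big)\dd\nu+O_*(T^{-8}).
\]
By \eqref{high}, we may restrict to $H_{t_0}\le t_0$. For $0\le x,z\le T^{1/10}$, \eqref{B4} gives
\[
T^{3/2}q_\tau(x,z)=\frac{xz}{\sqrt{4\pi}}\big(1+O(T^{-4/5})\big).
\]
By the definition \eqref{cdef} of $\fc(\ell)$, we obtain
\[
\mathcal I=s\fc(\ell)\Big(\frac1{2\pi}\int fF_{t_0}(H_{t_0}-b')^+\1\{H_{t_0}\le t_0\}\dd\nu+O_*(T^{-c})\Big)+O_*(T^{-8}).
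\]
In the integral, we replace $(H_{t_0}-b')^+\1\{H_{t_0}\le t_0\}$ by $H_{t_0}^+\wedge t_0$. By \eqref{high}, the error is $O(b\int F_{t_0}\dd\nu)+O_*(e^{-ct_0})$. In the main term and in this error, we then replace $\nu$ by Lebesgue measure. Both $F_{t_0}$ and $F_{t_0}(H^+_{t_0}\wedge t_0)$ are $(t_0+1)$-Lipschitz functions of $F_{t_0}$, so by \eqref{mod} this costs $O_*(T\rho^c)$. By \eqref{Wsmall}, and since $b\le T^{1/100}$, we have $bW_{t_0}(\bT)=O_*(T^{-c})$. So the bracket equals $D_{t_0}(f)+O_*(T^{-c})$. By Proposition~\ref{prop:der},
\[
\mathcal I=s\fc(\ell)\D(f)+O_*\big((1+s\fc(\ell))T^{-c}\big).
\]
Together with Lemma~\ref{lem:poisson}, this shows that
\[
\E\big[\xi e^{-\mathcal N^p}\big]=\E\big[\xi e^{-s\fc(\ell)\D(f)}\big]+O\big((1+s\fc(\ell))T^{-c}\big).
\]
The function $x\mapsto e^{-x^p}$ is bounded, Lipschitz and decreasing. So the two claims of Lemma~\ref{lem:good} give the upper and the lower bound on $\mathrm{Err}$, respectively. This completes the proof of Proposition~\ref{prop:main}, and hence of Theorem~\ref{thm:super}. \qed

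\appendix

\section{Properties of the C$\beta$E model}\label{A:model}

\paragraph{\bf Moments}
At a fixed point of the circle, the increments of $\varphi_j$ are independent and distributed as $\log(1-\alpha_j)$. For $\Re\zeta>-1-\beta_j$, the binomial series and Gauss's summation formula give (see \cite{BNR})
\[
\E|(1-\alpha_j)^\zeta|=\frac{\Gamma(1+\beta_j)\Gamma(1+\beta_j+\Re\zeta)}{|\Gamma(1+\beta_j+\zeta/2)|^2}=1+\frac{|\zeta|^2}{2\beta(j+1)}+O\Big(\frac1{(j+1)^2}\Big).
\]
Consequently,
\begin{equation}\label{mom}
\E|e^{\zeta(\varphi_n(1)-\varphi_m(1))}|=\Big(\frac{n+1}{m+1}\Big)^{|\zeta|^2/2\beta}\exp O\Big(\frac1{m+1}\Big).
\end{equation}
This holds uniformly on compact subsets of $\{\Re\zeta>-1\}$. If $m\ge m_0$, it holds uniformly on any given compact subset of $\bC$. In particular, locally uniformly in $r>0$ with $r\Re\zeta>-1$,
\begin{equation}\label{Fmom}
\E F_t^r\asymp e^{\lambda^2(r^2-r)t}.
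\end{equation}
Jensen's inequality under the measure $F_t\dd\P$ gives $\E[F_t\log^+F_t]\le\delta^{-1}\log(1+\E F_t^{1+\delta})$. Hence
\begin{equation}\label{Flog}
\E[F_t|\log F_t|]+\E[F_t|H_t|]\lesssim1+t.
\end{equation}

\paragraph{\bf Proof of \eqref{mart}}
We use the following fact from \cite[Proposition 3.6]{CN}, recalled in \cite[Appendix A]{LN}. For $|z|<1$, $\varphi_N(z)\to\varphi(z)$ almost surely, and $\sup_N\E e^{a|\varphi_N(z)|}<\infty$ for every $a>0$.

Let $\mathsf K(r)=\int|(1-re^{\i x})^\zeta|\frac{\dd x}{2\pi}$. Since $\Re\zeta>-1$, this function is continuous on $[0,1]$, and it is at least $1$. Let $\varrho$ be the modulus of continuity of $\log\mathsf K$, which is bounded. Put $k=\lfloor e^t\rfloor$ and $z=re^{\i\theta}$. By Lemma~\ref{lem:affine}, for $N>k$,
\[
\E_t|e^{\zeta\varphi_N(z)}|=|e^{\zeta\varphi_k(z)}|\;\E_t\big[|e^{\zeta S(0)}|\,\mathsf K(|B_k(z)||w|)\big],
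\]
where $(S(0),w)$ is independent of $\F_t$. We compare $\mathsf K(|B_k(z)||w|)$ with $\mathsf K(|w|)$, and let $N\to\infty$ along a subsequence. This gives a deterministic $C(z)\in(0,\infty)$ such that
\[
\E_t|e^{\zeta\varphi(z)}|=C(z)\,|e^{\zeta\varphi_k(z)}|\,e^{\epsilon(z)},\qquad|\epsilon(z)|\le\varrho(1-|B_k(z)|).
\]
As $r\to1$, $\epsilon(z)\to0$ boundedly, and $|e^{\zeta\varphi_k(z)}|$ converges almost surely to its boundary value. By subharmonicity and rotation invariance, $\E|e^{\zeta\varphi_k(z)}|\le\E|e^{\zeta\varphi_k(1)}|$. So this convergence also holds in $L^1$. Therefore $\E_t|e^{\zeta\varphi(z)}|/\E|e^{\zeta\varphi(z)}|\to F_t(\theta)$ in $L^1$, for each $\theta$. We integrate against $f$ and use \eqref{GMC}. \qed

\section{Brownian estimates}\label{A:BM}

Consider a Brownian motion with drift $\varepsilon=1-\lambda^2\ge0$ and variance $2\lambda^2$, where $\lambda$ is bounded away from zero. Let $\Pi_\tau(x)$ be the probability that, started from $x$, it stays positive up to time $\tau\ge1$. By the reflection principle, its minimum on $[0,\tau]$ has a density, and
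\begin{equation}\label{B1}
\text{this density is }O(\varepsilon+\tau^{-1/2}),\qquad\text{so that}\qquad\Pi_\tau(x)\lesssim x^+(\varepsilon+\tau^{-1/2}).
\end{equation}
From $x>0$, the hitting time of zero has density
\begin{equation}\label{B2}
\frac{x}{\sqrt{4\pi\lambda^2\tau^3}}\exp\Big(-\frac{(x+\varepsilon\tau)^2}{4\lambda^2\tau}\Big)\lesssim\min\big(\tau^{-1},\,x\tau^{-3/2}e^{-\varepsilon^2\tau/4}\big),
\end{equation}
and $\Pi_\infty(x)=1-e^{-\varepsilon x/\lambda^2}$. With $\varepsilon,t,e_T$ as in Section~\ref{sec:der}, these formulae give
\begin{equation}\label{B3}
\Pi_{T-t}(x)=e_T\,x\,\big(1+O(T^{-1/5})\big),\qquad0\le x\le T^{1/10}.
\end{equation}

Now let $\lambda=1$. The transition density of the process killed at zero is
\begin{equation}\label{B4}
q_\tau(x,z)=\frac{e^{-(x-z)^2/4\tau}}{\sqrt{4\pi\tau}}\big(1-e^{-xz/\tau}\big)\,\1\{x,z>0\}.
\end{equation}
It is symmetric. For $x>0$, it satisfies $\int q_\tau(x,z)\dd z\lesssim x\tau^{-1/2}$ and $\int zq_\tau(x,z)\dd z=x$. For $u,v,a>0$, \eqref{B4} also gives
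\[
0\le q_\tau(u,v)-q_\tau(u-a,v-a)\lesssim a(u+v)\tau^{-3/2}.
\]
Consider three consecutive time intervals, of lengths $\tau_1,\tau_2,\tau_3$. The probability that the path from $x>0$ stays positive throughout, goes below $a$ during the second interval, and ends below $a'$ is
\begin{equation}\label{B5}
\int_0^{a'}\!\!\iint q_{\tau_1}(x,u)\big[q_{\tau_2}(u,v)-q_{\tau_2}(u-a,v-a)\big]q_{\tau_3}(v,z)\,\dd u\,\dd v\,\dd z\lesssim\frac{x\,a\,a'^2}{\tau_2^{3/2}}\big(\tau_1^{-1/2}+\tau_3^{-1/2}\big).
\end{equation}

\end{document}
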